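\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}^1(\mathbb{F}_p)}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\leg}[2]{\Big(\frac{#1}{#2}\Big)}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[A large sieve inequality in half-integral weight]{An optimal large sieve inequality for cusp forms of half-integral weight}
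\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $c(n)$ be the normalized Fourier coefficients of a holomorphic cusp form of half-integral weight. We prove that the matrix $(c(mn))$, with $m\le M$ and $n\le N$ squarefree, has norm $O((MN)^\eps(M+N)^{1/2})$. This is the optimal form of a bilinear estimate of Duke and Iwaniec. It lowers their exponent for the sum of $c(p)$ over primes from $155/156$ to $5/6$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{DI}, Duke and Iwaniec showed that the Fourier coefficients of a cusp form of half-integral weight are very far from multiplicative. If
\[
f(z)=\sum_{n\ge1}c(n)\,n^{(k-1)/2}e(nz)
\]
is such a form, of weight $k\ge5/2$, their bilinear estimate states that
\begin{equation}\label{eq:DI}
\sum_{m\le M}\Big|\sumstar_{n\le N}a_nc(mn)\Big|^2\ll(MN)^\eps\big(M+M^{1/2}N^2\big)\sumstar_{n\le N}|a_n|^2
\end{equation}
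for arbitrary complex numbers $a_n$. The star restricts a sum to squarefree integers. With the help of \eqref{eq:DI} they obtained $\sum_{p\le X}c(p)\ll X^{155/156+\eps}$. Dunn \cite{Du}, whose introduction reviews these results, has proved analogues for cubic metaplectic cusp forms. We know of no improvement of either bound in half-integral weight.

The trivial bound for the constant in \eqref{eq:DI} is $MN$. So even if $m$ is also squarefree, and may be exchanged with $n$, the inequality gives nothing when $M^{1/2}\le N\le M^2$. The best constant one could hope for is $M+N$, which is what Heath-Brown \cite{HB} proved, up to $(MN)^\eps$, with the Jacobi symbol in place of $c(mn)$. We show that this hope is justified.

\begin{thm}\label{thm:main}
Let $k\ge3/2$ be half an odd integer, let $4\mid L$, and let $f\in S_k(\Gamma_0(L),\psi)$. For all $\eps>0$, all $M,N\ge1$ and all complex numbers $a_n$,
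\begin{align}
\sumstar_{m\le M}\Big|\sumstar_{n\le N}a_nc(mn)\Big|^2&\ll_{f,\eps}(MN)^\eps(M+N)\sumstar_{n\le N}|a_n|^2,\label{eq:main}\\
\sum_{m\le M}\Big|\sumstar_{n\le N}a_nc(mn)\Big|^2&\ll_{f,\eps}(MN)^\eps\big(M+M^{1/2}N\big)\sumstar_{n\le N}|a_n|^2.\label{eq:main2}
\end{align}
\end{thm}

\begin{rem}
Suppose that $\sum^*_{n\le X}|c(n)|^2=X^{1+o(1)}$. Then neither term of \eqref{eq:main} can be lowered by a power. For the first, take $a_n$ supported at $n=1$. For the second, take $a_n=\overline{c(n)}$ and keep only $m=1$.
\end{rem}

Vaughan's identity turns the theorem into the following bounds.

\begin{cor}\label{cor:primes}
For $f$ as in Theorem \ref{thm:main} and $X\ge2$,
\[
\sum_{p\le X}c(p)\ll_{f,\eps}X^{5/6+\eps},\qquad\sum_{n\le X}\mu(n)c(n)\ll_{f,\eps}X^{5/6+\eps}.
\]
\end{cor}

The proof rests on the fact that, suitably corrected at finitely many primes, the Rankin--Selberg series
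\[
L\Big(2s,\leg{\cdot}{n_1n_2}\Big)\sum_{m}c(mn_1)\overline{c(mn_2)}\,m^{-s}
\]
has a functional equation of conductor only $n_1n_2$, whose dual side is the same series with $n_1$ and $n_2$ exchanged. We combine this with the symmetry of $c(mn)$ in a self-improving argument, in which the main terms of a sum and of its dual cancel. That technique is due to Heath-Brown \cite{HB}; Goldmakher and Louvel \cite{GL} carried it out over number fields, using the functional equation of Hecke $L$-functions. Two new difficulties arise here. The Dirichlet $L$-function above forces us to enlarge the matrix $c(mn)$ by quadratic twists in both variables. Also, the squares dividing $m$ contribute an Euler product which depends on the other variables, and from which a fixed $L$-function has to be extracted. At primes shared by two indices we add positive terms that make the functional equation exact. A modification of this kind is used for the Jacobi symbol by Jiang, Lau and Tang \cite{JLT}.

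The paper is arranged as follows. Section \ref{sec:forms} collects what we need about forms of half-integral weight, and Section \ref{sec:FE} proves the functional equation. In Section \ref{sec:overview} we derive the results above from a recursive bound, Theorem \ref{thm:rec}. Section \ref{sec:pos} uses positivity to reduce that bound to Proposition \ref{prop:S}, whose proof occupies Sections \ref{sec:explicit} and \ref{sec:Psi}. Implied constants may depend on $f$ and $\eps$.

\section{Forms of half-integral weight}\label{sec:forms}

Put $\kappa=k-\frac12$. The \emph{coefficients} of a form $g$ are always the numbers $c_g(\xi)$ in $g(z)=\sum_{\xi\in\Q_{>0}}c_g(\xi)\xi^{(k-1)/2}e(\xi z)$.

\subsection{Standard facts}
Let $g\in S_k(\Gamma_0(L),\psi)$. Since $(\Im z)^{k/2}g(z)$ is bounded, we have, uniformly in real $\vartheta$,
\begin{equation}\label{eq:Hecke}
\sum_{n\le X}|c_g(n)|^2\ll_g X,\qquad\sum_{n\le X}c_g(n)e(n\vartheta)\ll_g X^{1/2}\log2X.
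\end{equation}
For $p\nmid L$ the operator $\overline\psi(p)p^{1-k}T(p^2)$ is self-adjoint. By \cite[Theorem 1.7]{Sh} it sends $g$ to the form with coefficients
\begin{equation}\label{eq:Shimura}
\overline\psi(p)c_g(p^2n)+p^{-1/2}\leg{(-1)^\kappa n}{p}c_g(n)+\psi(p)c_g(n/p^2).
\end{equation}
The unary theta series, which occur only for $k=3/2$, have eigenvalues $\pm(p^{1/2}+p^{-1/2})$. If $g$ is orthogonal to them, its Shimura lifts are cusp forms of weight $2\kappa$ \cite{Sh,Ni,Ci}. Deligne's bound \cite{De} then gives
\begin{equation}\label{eq:Deligne}
c_g(nu^2)\ll_{g,n,\eps}u^\eps\qquad(u\ge1).
\end{equation}

Except where we say otherwise, $f$ is from now on a non-zero eigenform of the operators \eqref{eq:Shimura}, orthogonal to the unary theta series. By the same results its eigenvalues are $\lambda(p)=\alpha_p+\overline\alpha_p$ with $|\alpha_p|=1$. Extend $\lambda$ multiplicatively by $\sum_j\lambda(p^j)t^j=(1-\lambda(p)t+t^2)^{-1}$, and put
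\[
R_p(t)=(1-t^2)^{-2}(1-\alpha_p^2t^2)^{-1}(1-\overline\alpha_p^2t^2)^{-1}=(1-t^4)^{-1}\sum_{j\ge0}\lambda(p^j)^2t^{2j}.
\]
For the multiple $Q$ of $L$ fixed below, $R(s)=\prod_{p\nmid Q}R_p(p^{-s})$ is the partial Rankin--Selberg $L$-function, at $2s$, of the Shimura lift and its conjugate. It is therefore holomorphic in $\Re s>0$ apart from a simple pole at $s=1/2$, and grows polynomially in vertical strips \cite{Li}. Its prime number theorem \cite[\S\S5.6, 5.12]{IK} reads
\begin{equation}\label{eq:PNT}
\sum_{p\le P,\ p\nmid Q}\lambda(p)^2\sim P/\log P.
\end{equation}

\subsection{Splitting the Hecke operator}
Consider the group of pairs $(\gamma,\phi)$, with $\gamma=\mat abcd\in\mathrm{GL}_2^+(\Q)$ and $\phi$ a holomorphic square root of $(\det\gamma)^{-1/2}(cz+d)$. It acts by $g|(\gamma,\phi)=\phi(z)^{-2k}g(\gamma z)$. Let $\Mp_2(\Z)$ and $\Mp_2(\Q)$ be the subgroups lying over $\SL_2(\Z)$ and $\SL_2(\Q)$. Let $j(\gamma,z)$ be the theta multiplier on $\Gamma_0(4)$, and put $\gamma^*=(\gamma,j(\gamma,z))$ for $\gamma\in\Gamma(4)$. A cusp form has \emph{level} $Q$ if it is fixed by $\Gamma(Q)^*$. With $D_n=(\mat n001,n^{-1/4})$, the form $g|D_n$ has coefficients $n^{1/2}c_g(\xi/n)$. The explicit formula for $j$ gives
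\begin{equation}\label{eq:conj}
D_n\gamma^*D_n^{-1}=\mat a{nb}{c/n}d^*\cdot\big(1,(\tfrac nd)\big)\qquad(\gamma\in\Gamma(4),\ 4n\mid c).
\end{equation}
For a square $Q$ divisible by $4$, we say that $g$ has \emph{type $\psi$ modulo $Q$} if $g(\gamma z)=\psi(d)j(\gamma,z)^{2k}g(z)$ for all $\gamma\in\SL_2(\Z)$ with $Q\mid b$ and $Q\mid c$. Equivalently, $g(Qz)\in S_k(\Gamma_0(Q^2),\psi)$.

Matrices act on the right on $\PP$, whose points are written as rows. We put $0=(1:0)$ and $\infty=(0:1)$, and write $\{\xi\}_p$ for the $p$-adic fractional part.

\begin{lem}\label{lem:T}
For odd primes $p$ and $u\in\PP$ there are linear operators $T_{p,u}$, defined on cusp forms of level prime to $p$, with the following properties.
\begin{enumerate}
\item $T_{p,u}$ changes the level only at $p$, and operators at different primes commute.
\item $(T_{p,u}g)|\gamma=T_{p,u\gamma}(g|\gamma)$ for all $\gamma\in\Mp_2(\Z)$.
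\item The coefficients of $T_{p,(1:b)}g$ are those of $T_{p,0}g$ multiplied by $e(\{b\xi\}_p)$.
\item If $g$ has type $\psi$ modulo $Q$ and $p\nmid Q$, then $T_{p,0}g$ and $T_{p,\infty}g$ have type $\psi$ modulo $Qp^2$. Their coefficients are, respectively,
\[
p^{-1/2}\overline\psi(p)c_g(p^2\xi)1_{v_p(\xi)\ge-1}\qquad\text{and}\qquad\leg{(-1)^\kappa\xi}{p}c_g(\xi)+p^{1/2}\psi(p)c_g(\xi/p^2).
\]
\end{enumerate}
\end{lem}

\begin{proof}
The completion of $\Mp_2(\Q)$ with respect to the subgroups $\Gamma(Q)^*$ is a central double cover of $\SL_2$ of the finite adeles, and it acts on the space of cusp forms of all levels; see \cite{Ge}. The preimage $\mathcal G_p$ of $\SL_2(\Q_p)$ commutes with every element whose component at $p$ is trivial, because $\SL_2(\Q_p)$ is perfect. The closure of $\Gamma(4)^*$ contains a copy $\mathcal K_p$ of $\SL_2(\Z_p)$, which fixes the forms of level prime to $p$.

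Let $\delta\in\mathcal G_p$ lie over $\diag(p^{-1},p)$. Write $\delta=\sigma\delta_0$, where $\delta_0=(\diag(p^{-1},p),p^{1/2})\in\Mp_2(\Q)$ acts as $D_{p^2}^{-1}$. Then $\sigma$ has component $\diag(p,p^{-1})$ at all primes except $p$. So there is a fourth root of unity $\zeta$ such that $\zeta\,g|\sigma=\overline\psi(p)g$ for every $g$ as in (4). By \eqref{eq:conj}, $g|\delta$ is fixed by the subgroup $\mathcal K'\subset\mathcal K_p$ of matrices whose upper right entry is divisible by $p^2$. Define
\[
T_{p,u}g=\zeta p^{-1/2}\sum_h g|\delta h,
\]
where $h$ runs over the $p$ cosets in $\mathcal K'\backslash\mathcal K_p$ whose top row reduces to $u$.

Property (1) is clear. For (2), write $\gamma$ as an element of $\mathcal K_p$ times an element commuting with $\mathcal G_p$. The element $\mat1b01\in\mathcal K_p$ multiplies coefficients by $e(\{b\xi\}_p)$. This gives (3) and the first formula in (4). The statement about types follows from (2). Finally, $\sum_uT_{p,u}$ is a multiple of the double coset operator $T(p^2)$, and the $p^2$ cosets with $u\ne\infty$ give $p^{1/2}$ times the first term of \eqref{eq:Shimura}. Hence $T_{p,\infty}$ gives $p^{1/2}$ times the other two.
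\end{proof}

\subsection{A vector-valued form and its coefficients}
The forms $f|\gamma$ with $\gamma\in\Mp_2(\Z)$ span a space of finite dimension. Fix a square $Q$, divisible by $8L$, which is a level for all of them. The diagonal subgroup of $\SL_2(\Z/Q\Z)$ is abelian, so the space has an orthonormal basis $(f_\iota)$ for the Petersson product in which each $f_\iota$ has a type $\psi_\iota$ modulo $Q$, and $f_1$ is a multiple of $f$. Write $c_\iota$ for the coefficients of $f_\iota$. The vector $F=(f_\iota)$ satisfies
\[
F|\gamma=\rho(\gamma)F\qquad(\gamma\in\Mp_2(\Z)),
\]
where $\rho$ is unitary and trivial on $\Gamma(Q)^*$. By Lemma \ref{lem:T}(2), $\sum_uT_{p,u}$ commutes with $\Mp_2(\Z)$. Thus
\begin{equation}\label{eq:eigen}
\sum_uT_{p,u}F=p^{1/2}\lambda(p)F\qquad(p\nmid Q).
\end{equation}
So every $f_\iota$ has the eigenvalues $\lambda(p)$, and is orthogonal to the unary theta series.

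Let $\X$ be the set of fourth-power-free positive integers prime to $Q$. Each is uniquely $m\ell^2$ with $m,\ell$ squarefree. For squarefree $m,n$ put $m*n=mn/(m,n)^2$, and make $\X$ an abelian group by $m\ell^2*n\ell'^2=(m*n)(\ell*\ell')^2$. We define $i\oplus j$ by $p^i*p^j=p^{i\oplus j}$. The letter $\eta$ denotes a positive element of $Q^{-1}\Z$ which is a unit at all $p\nmid Q$. Put
\begin{equation}\label{eq:C}
C(m\ell^2)=C_{\iota,\eta}(m\ell^2)=c_\iota(\eta m)\prod_{p\mid\ell}\leg{(-1)^\kappa\eta m/(m,p)}{p}.
\end{equation}
For fixed $\ell$ we then have
\begin{equation}\label{eq:twist}
C(x*\ell^2)=\pm\chi_\ell(x)C(x)\qquad(x\in\X),
\end{equation}
with a character $\chi_\ell$ of $\X$ and a sign independent of $x$.

Let $V=\C^4$, with orthonormal basis $e_0,e_1,e_2,e_3$. We regard $C$ as the linear form on $\bigotimes_{p\nmid Q}V$ (almost all factors being $e_0$) which sends $\bigotimes_pe_{v_p(x)}$ to $C(x)$. Fix $\iota$ and $p\nmid Q$, and abbreviate $\psi=\psi_\iota(p)$ and $\lambda=\lambda(p)$. For $j\ge0$ put
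\begin{gather*}
w_{2j}=\psi^j\big(\lambda(p^j)e_0-p^{-1/2}\lambda(p^{j-1})e_2\big),\qquad w_{2j+1}=\psi^j\lambda(p^j)e_1,\\
b_j=1_{j=0}\,e_2+p^{1/2}\psi\,w_{j-2},
\end{gather*}
where $\lambda(p^{-1})=0$ and $w_j=0$ for $j<0$. These vectors solve the recurrence
\begin{equation}\label{eq:rec}
\overline\psi\,w_{j+2}+p^{-1/2}b_j=\lambda w_j\qquad(j\ge0)
\end{equation}
that comes from \eqref{eq:Shimura}. Consequently
\begin{equation}\label{eq:coeff}
c_\iota\Big(\eta\prod_{p\nmid Q}p^{j_p}\Big)=C_{\iota,\eta}\Big(\bigotimes_pw_{j_p}\Big).
\end{equation}
By Lemma \ref{lem:T}(4), applying $T_{p,\infty}$ replaces $w_j$ in \eqref{eq:coeff} by $b_j$. Applying $T_{p,0}$ replaces it by $p^{-1/2}\overline\psi\,w_{j+2}1_{j\ge-1}$.

\section{A self-dual family of Rankin--Selberg series}\label{sec:FE}

We work with power series in $t$ whose coefficients are matrices on $V$; a star denotes the coefficientwise adjoint. For sequences of vectors put $[a,b]=\sum_{j\ge0}a_jb_j^*t^j$, and let $w^+$ be the shifted sequence $(w_{j+1})_{j\ge0}$. Let $Je_i=e_{i\oplus2}$, and let $\chi$ be the involution $X\mapsto JXJ$ on matrices. Define
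\[
A=(1-\chi t^2)^{-1}[w,w],\qquad A'=(1-\chi t^2)^{-1}\big([w^+,w^+]+t[b,b]\big),
\]
and
\begin{equation}\label{eq:Phi}
\begin{aligned}
\Phi_{00}&=A,\\
\Phi_{10}&=[w^+,w],&\Phi_{11}&=25(1+\chi)A',\\
\Phi_{20}&=[b,w]+p^{1/2}\lambda\chi t^2A,\qquad&\Phi_{22}&=25(1+\chi)(1+pt^2)^2A,\\
\Phi_{30}&=\chi[w^+,b],&\Phi_{33}&=25(1+\chi)(1+pt^2)^2A'.
\end{aligned}
\end{equation}
Put $\Phi_{0i}=\Phi_{i0}^*$, and $\Phi_{ij}=0$ if $i,j$ are distinct and non-zero. If $Y=p^{1/2}\psi t^2[w,w^{++}]$, then $[b,w]=e_2e_0^*+Y$, and \eqref{eq:rec} gives $(1-\chi t^2)\Phi_{20}=e_2e_0^*+Y+\chi Y^*$. Hence
\begin{equation}\label{eq:sym}
\Phi_{02}=\chi\Phi_{20}.
\end{equation}

Extend $C$ to matrices on $\bigotimes V$ by $C\langle ab^*\rangle=C(a)\overline{C(b)}$. For $y_1,y_2\in\X$ define
\begin{equation}\label{eq:Z}
Z(s;y_1,y_2)=\sum_{\iota,\eta}\eta^{-s}\,C_{\iota,\eta}\Big\langle\bigotimes_{p\nmid Q}\Phi_{v_p(y_1),v_p(y_2)}(p^{-s})\Big\rangle.
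\end{equation}
This is a Dirichlet series in $\nu^{-s}$, with $\nu\in Q^{-1}\Z_{>0}$ and coefficients $\ll(\nu y_1y_2)^{O(1)}$. We complete it to $\Lambda(s;y_1,y_2)=L_0(s)Z(s;y_1,y_2)$, where
\[
L_0(s)=(2\pi)^{-2s}\Gamma(s)\Gamma(s+k-1)\prod_{p\mid Q}(1-p^{-2s})^{-1}.
\]

\begin{prop}\label{prop:FE}
Let $y_i=n_i\ell_i^2\in\X$, with $n_1\equiv n_2\pmod Q$. Then $\Lambda(s;y_1,y_2)$ continues meromorphically to $\C$, decays rapidly in vertical strips, and satisfies
\[
\Lambda(s;y_1,y_2)=(y_1y_2)^{1/2-s}\Lambda(1-s;y_2,y_1).
\]
It is entire unless $n_1=n_2$. In that case it has at most simple poles at $0$ and $1$, and the residue at $1$ is $\ll(y_1y_2)^\eps(\ell_1*\ell_2)^{-1/2}$.
\end{prop}

We need the following Eisenstein series. Let $q,r$ be coprime and squarefree with $r\equiv1\pmod4$. Let $u$ be a line in $(\Z/q\Z)^2$, and let $\mathcal L_u\subset\Z^2$ be its preimage. Put
\[
E_u(z,s)=\tfrac12\pi^{-s}\Gamma(s)\sum_{\substack{0\ne(c,d)\in\mathcal L_u\\ r\mid c}}\leg dr\frac{(\Im z)^s}{|cz+d|^{2s}},\qquad\omega=\mat0{-1}r0.
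\]
Clearly $E_u(\gamma z,s)=(\frac dr)E_{u\gamma}(z,s)$ for $\gamma=\mat abcd\in\Gamma_0(r)$.

\begin{lem}\label{lem:Eis}
The function $E_u(z,s)$ is entire in $s$ if $r>1$. If $r=1$, its only poles are simple ones at $0$ and $1$, with residue $1/2q$ at $1$. Away from the poles it has moderate growth in $z$, uniformly in vertical strips, and
\[
E_u(\omega z,s)=\leg qr(q^2r^3)^{1/2-s}E_{u\omega}(z,1-s).
\]
\end{lem}

\begin{proof}
Write $E_u$ as the Mellin transform in $\tau$ of a sum of the Gaussians $\exp(-\pi\tau|cz+d|^2/\Im z)$, and apply Poisson summation on the cosets of $r\mathcal L_u$. The lattice $\mathcal L_u$ has covolume $q$, and its dual for the determinant pairing is $q^{-1}\mathcal L_u$. The Gauss sum attached to the dual vector $(c,d)/qr$ is $(\frac{qc}r)\sqrt r$. This gives the analytic assertions, as well as
\[
E_u(z,s)=\leg qr q^{1-2s}r^{1/2-2s}E'_u(z,1-s).
\]
Here $E'_u$ is defined like $E_u$, but with $(\frac cr)$ in place of $(\frac dr)$ and without the condition $r\mid c$. Since $(c,d)\omega=(rd,-c)$, we have $E_u'(\omega z,s)=r^sE_{u\omega}(z,s)$, and the lemma follows.
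\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:FE}]
Call $(v_p(y_1),v_p(y_2))$ the \emph{class} of $p\nmid Q$. We may assume that no class has two distinct non-zero entries, since otherwise both series vanish. Let $r_1$, $r_2$, $r_0$, $q$ be the products of the primes whose classes lie in
\[
\{(1,0),(3,0)\},\quad\{(0,1),(0,3)\},\quad\{(1,1),(3,3)\},\quad\{(2,0),(0,2)\}
\]
respectively, and put $r=r_1r_2$. As $n_i=r_0r_i$, we have $r_1\equiv r_2\pmod Q$. So $r\equiv1\pmod8$, and $(\frac pr)=1$ for $p\mid Q$.

Every product $C(m_1\ell^2)\overline{C(m_2\ell'^2)}$ occurring in \eqref{eq:Z} has $m_1*m_2=r$. By \eqref{eq:C}, applying $\chi$ to the factor at $p$ therefore multiplies the whole series by a constant. This constant is $(\frac rp)=(\frac pr)$ if $p\nmid r$, and $(\frac{r/p}p)$ if $p\mid r$.

\emph{The integral.} For $u=(u_p)\in\prod_{p\mid qr_0}\PP$, let $F_1^u$ and $F_2^u$ be obtained from $F$ by applying, at each prime, the two operators in the second column of the table. For the classes $(0,i)$ the two operators are exchanged.
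\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c}
\text{class}&\text{operators}&\text{factor of }I&\text{factor of }\widehat I\\\hline
(0,0),(2,2)&1,\ 1&A&A\\
(1,1),(3,3)&T_{p,u_p},\ T_{p,u_p}&t^{-1}A'&t^{-1}A'\\
(2,0)&T_{p,u_p},\ 1&\Phi_{20}&\Phi_{20}\\
(1,0)&T_{p,0},\ 1&\overline\psi[w^+,w]&\psi pt^2[w,w^+]\\
(3,0)&T_{p,0},\ T_{p,\infty}&\overline\psi[w^+,b]&\psi[b,w^+]
\end{array}
\]
Define $\widehat F_i^u$ in the same way, but with $T_{p,0}$ and $T_{p,\infty}$ interchanged at the primes dividing $r$. With $u_i=uD_{r_i}^{-1}$ and the standard Hermitian product on vectors, put
\[
P_u=(\Im z)^k\big\langle F_1^{u_1}|D_{r_1},F_2^{u_2}|D_{r_2}\big\rangle,\qquad\widehat P_u=(\Im z)^k\big\langle\widehat F_1^{u_2}|D_{r_2},\widehat F_2^{u_1}|D_{r_1}\big\rangle.
\]

Let $\gamma\in\Mp_2(\Z)$ lie over $\mat abcd\in\Gamma_0(r)$, and put $\gamma_i=D_{r_i}\gamma D_{r_i}^{-1}\in\Mp_2(\Z)$. The matrices of $\gamma_1$ and $\gamma_2$ are congruent modulo $Q$. So $\rho(\gamma_1)=\pm\rho(\gamma_2)$, and the sign is a character of $\Gamma_0(r)$. By \eqref{eq:conj} it agrees with $(\frac dr)$ on $\Gamma(Q)\cap\Gamma_0(r)$. The quotient of the two is thus a character of $\SL_2(\Z/Q\Z)$. It is trivial on $\mat1101$, whose conjugates generate that group, so the sign is always $(\frac dr)$. At $p\mid r_1$ the element $\gamma_1$ fixes $0$ and $\gamma_2$ fixes $\infty$, and the reverse holds at $p\mid r_2$. Lemma \ref{lem:T}(2) now gives
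\[
P_u(\gamma z)=\leg drP_{u\gamma}(z),
\]
and likewise for $\widehat P_u$. Next let $S=(\mat0{-1}10,\sqrt z)$, and lift $\omega$ with $\phi=r^{1/4}\sqrt z$. Then $D_{r_1}\omega$ acts as $SD_{r_2}$, and $D_{r_2}\omega$ acts as $SD_{r_1}$. Since $S$ interchanges $0$ and $\infty$, and $\rho(S)$ is unitary, we get $P_u(\omega z)=\widehat P_{u\omega}(z)$.

Let $I(s)$ be the integral of $\sum_uP_u(z)E_u(z,s)$ over $\Gamma_0(r)\backslash\mathbb H$ against hyperbolic measure, where $E_u$ depends only on the components of $u$ at $q$. Define $\widehat I(s)$ similarly from $\widehat P_u$. Substituting $\omega z$ for $z$ and using Lemma \ref{lem:Eis}, we obtain
\begin{equation}\label{eq:IFE}
I(s)=\leg qr(q^2r^3)^{1/2-s}\widehat I(1-s).
\end{equation}

\emph{Unfolding.} Write $(c,d)=l\cdot(0,1)\gamma$ with $l\ge1$ and $\gamma\in\Gamma_0(r)$. For large $\Re s$ this gives
\[
I(s)=\pi^{-s}\Gamma(s)\sum_{l\ge1}\leg lrl^{-2s}\int_0^\infty\!\!\int_0^1\sum_{u}P_u(x+iy)\,y^{s-2}\,dx\,dy,
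\]
where now $u_p=\infty$ whenever $p\mid q$ and $p\nmid l$. Insert the Fourier expansions and use \eqref{eq:coeff}. We find that $I(s)$ is $(4\pi)^{1-k}L_0(s)$ times a series of the form \eqref{eq:Z}, with the local factors listed in the table (and their adjoints for the classes $(0,i)$). The same holds for $\widehat I$. In detail, with $j$ the valuation of the frequency at $p$:
\begin{itemize}
\item For the classes $(i,i)$, the powers of $p$ in $l$ give $(1-\chi t^2)^{-1}$. If $i$ is even, the sum over $j$ gives $[w,w]$. If $i$ is odd, $u_p=\infty$ gives $[b,b]$. Each of the other $p$ points gives $p^{-1}t^{-1}[w^+,w^+]$, because the phases from Lemma \ref{lem:T}(3) cancel.
\item For the class $(2,0)$, the terms with $p\nmid l$ give $[b,w]$. By \eqref{eq:eigen}, the others give $p^{1/2}\lambda\chi t^2A$.
\item For $p\mid r_1$, the first form in $I$ contributes $\overline\psi w_{j+1}$ with $j\ge0$, and the second contributes $w_j$ or $b_j$. In $\widehat I$ the first contributes $b_j$, and the second $p^{1/2}w_{j-1}$ or $\overline\psi w_{j+1}$.
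\end{itemize}

The factors $\psi$ cancel, since $\psi_\iota(r_1)=\psi_\iota(r_2)$. Let $r'$ be the product of the primes of class $(1,0)$ or $(0,1)$, and $r''$ the product of those of class $(2,2)$ or $(3,3)$. Comparing the table with \eqref{eq:Phi}, and using \eqref{eq:sym}, we find
\[
\Lambda(s;y_1,y_2)=\Pi(s)r_0^{-s}I(s),\qquad\Lambda(s;y_2,y_1)=\leg qr\Pi(s)r_0^{-s}(r')^{2s-1}\widehat I(s),
\]
with the same function
\[
\Pi(s)=\pm(4\pi)^{k-1}\prod_{p\mid(y_1,y_2)}25\Big(1+\leg rp\Big)\prod_{p\mid r''}(1+p^{1-2s})^2
\]
in both formulas. Now $\Pi(s)=(r'')^{2-4s}\Pi(1-s)$ and $(r'')^4r_0^2q^2r^3(r')^{-2}=y_1y_2$. So \eqref{eq:IFE} is the stated functional equation. Away from the poles $I(s)$ is bounded in vertical strips, and rapid decay follows from Stirling's formula and the Phragm\'en--Lindel\"of principle.

\emph{The residue.} Poles occur only if $r=1$. Then $n_1=n_2$ and $q=\ell_1*\ell_2$, and the residue of $I$ at $1$ is $(2q)^{-1}\int\sum_uP_u$. By \eqref{eq:eigen}, summing over $u_p$ for $p\mid q$ produces the factor $q^{1/2}\lambda(q)$. It remains to bound $\prod_{p\mid r_0}(p+1)$ squared Petersson norms of forms $\prod_{p\mid r_0}T_{p,u_p}F$. By Lemma \ref{lem:T}(2) we may take every $u_p=\infty$. Now $T_{p,\infty}$ at most doubles the norm: the first term in its formula is a difference of two mutually orthogonal projections, and the second is $p^{-1/2}\psi(p)g|D_{p^2}$. So the residue of $I$ is $\ll(qr_0)^\eps q^{-1/2}r_0$, as required.
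\end{proof}

\section{Overview of the proof of Theorem \ref{thm:main}}\label{sec:overview}

From now on $x$ and $y$ range over $\X$. For $H,N\ge1$ put
\[
B(H,N)=B_{\iota,\eta}(H,N)=\sup_{\|a\|=1}\ \sum_{x\le H}\Big|\sum_{y\le N}a_yC_{\iota,\eta}(x*y)\Big|^2,
\]
where $\|\cdot\|$ is the $\ell^2$ norm. A matrix and its transpose have the same norm, so
\begin{equation}\label{eq:dual}
B(H,N)=B(N,H).
\end{equation}
For $0<\theta\le1$ we consider the statement
\begin{equation*}\tag{$E_\theta$}
B_{\iota,\eta}(H,N)\ll(\eta HN)^\eps(N+HN^\theta)\quad\text{for every }\eps>0,\text{ uniformly in }\iota,\eta,H,N.
\end{equation*}
Here and below, implied constants may also depend on $\theta$.

\begin{thm}\label{thm:improve}
$(E_\theta)$ implies $(E_{\theta/(1+\theta)})$.
\end{thm}

\begin{lem}\label{lem:initial}
$(E_1)$ is true.
\end{lem}

Together these give $(E_{1/j})$ for all $j\ge1$, and therefore
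\begin{equation}\label{eq:final}
B_{\iota,\eta}(H,N)\ll(\eta HN)^\eps(H+N).
\end{equation}
The substance of Theorem \ref{thm:improve} is the next estimate, which is proved in Sections \ref{sec:pos}--\ref{sec:Psi}.

\begin{thm}\label{thm:rec}
If $(E_\theta)$ holds, then
\[
B_{\iota,\eta}(H,N)\ll_\eta(HN)^\eps\big(H+N+H^{1/2}N^{(1+\theta)/2}\big).
\]
\end{thm}

The uniformity in $\eta$ lost here is recovered automatically.

\begin{lem}\label{lem:eta}
If the bound in $(E_\theta)$ holds with a constant depending on $\eta$, then $(E_\theta)$ holds.
\end{lem}

\begin{proof}
For $p\mid Q$ the operator $c_g(n)\mapsto c_g(pn)$ preserves $S_k(\Gamma_1(Q^2))$ \cite[Proposition 1.5]{Sh}. So as $\eta$ varies, the sequences $(c_\iota(\eta n))_{n\ge1}$ span a space of finite dimension. Choose a basis among them, indexed by finitely many $\eta_0$. The coordinates of a sequence are fixed linear combinations of finitely many of its terms. By \eqref{eq:Deligne}, those of $(c_\iota(\eta n))_n$ are therefore $O(\eta^\eps)$. Hence $C_{\iota,\eta}(m\ell^2)$ is a combination of the functions $(\frac{\eta\eta_0}\ell)C_{\iota,\eta_0}(m\ell^2)$ with coefficients $O(\eta^\eps)$. The Jacobi symbol is a character of $\X$, so it does not affect the norm of the matrix.
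\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:initial}]
Write $x=gm\ell^2$ and $y=gn\ell'^2$, with $gm$ and $gn$ squarefree and $(m,n)=1$. By \eqref{eq:Hecke} and the divisor bound,
\[
B(H,N)\le\sum_{x\le H}\sum_{y\le N}|C(x*y)|^2\le\sum_{g,\ell,\ell'}\ \sum_{mn\le HN/(g\ell\ell')^2}|c_\iota(\eta mn)|^2\ll_\eta(HN)^{1+\eps}.
\]
Now apply Lemma \ref{lem:eta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:improve}]
Theorem \ref{thm:rec} and \eqref{eq:dual} give
\[
B(H,N)\ll_\eta(HN)^\eps\big(H+N+N^{1/2}H^{(1+\theta)/2}\big).
\]
The last term equals $N^{(1-\theta)/2}(HN^{\theta/(1+\theta)})^{(1+\theta)/2}$, which is at most $N+HN^{\theta/(1+\theta)}$. Lemma \ref{lem:eta} finishes the proof.
\end{proof}

We now derive the results of the introduction from \eqref{eq:final}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By linearity, we may assume that $f$ is either a unary theta series or an eigenform as in Section \ref{sec:forms}. In the first case $c(n)\ll n^{1/4}$, and $c$ is supported on one square class. So each $m$ meets at most one squarefree $n$, while $\sum_{m\le M}|c(mn)|^2\ll(M/n)^{1/2}(Mn)^{1/2}=M$. Both bounds follow.

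In the second case we claim that, for $u\ge1$,
\begin{equation}\label{eq:u}
\sumstar_{m\le M}\ \sumstar_{n\le N}a'_ma_nc(u^2mn)\ll(uMN)^\eps(M+N)^{1/2}\|a'\|\,\|a\|.
\end{equation}
After fixing $(m,Q)$ and $(n,Q)$, we may suppose that $m,n$ are prime to $Q$ and that the coefficient is $c_1(\eta v^2mn)$, with $(v,Q)=1$ and $\eta v^2\ll u^2$. Write $m=gm'$ and $n=gn'$ with $(m',n')=1$. By \eqref{eq:coeff},
\[
c_1(\eta v^2mn)=\psi_1(vg)\sum_{d\mid vg}\frac{\mu(d)\lambda(vg/d)}{\sqrt d}\leg{(-1)^\kappa\eta m'n'}{d}C_{1,\eta}(m'*n').
\]
Detect $(m',n')=1$ by a sum of $\mu(h)$ over $h\mid(m',n')$, and absorb the Jacobi symbol into the sequences. For fixed $g,d,h$ apply \eqref{eq:final} to the restrictions of $a'$ and $a$ to multiples of $gh$. Cauchy's inequality in $g,h$ and the divisor bound then give \eqref{eq:u}.

The case $u=1$ is \eqref{eq:main}. For \eqref{eq:main2}, write $m$ as $u^2$ times a squarefree number, and sum the resulting bounds $(MN)^\eps(M/u^2+N)$ over $u\le M^{1/2}$.
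\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:primes}]
A unary theta series contributes $O(1)$, so let $f$ be an eigenform as in Section \ref{sec:forms}. Proper prime powers contribute $O(X^{3/4+\eps})$, by \eqref{eq:Hecke} and Cauchy's inequality. It thus suffices to sum $c(n)$ against the von Mangoldt and M\"obius functions. Vaughan's identities \cite[\S13.4]{IK}, with both parameters $X^{1/3}$, leave two kinds of sums.

The linear sums are $\ll X^\eps\sum_{d\le X^{1/3}}\max_{Y\le X}|\sum_{n\le Y,\,d\mid n}c(n)|$. This is $\ll X^{5/6+2\eps}$, on detecting $d\mid n$ with additive characters in \eqref{eq:Hecke}.

The bilinear sums, once the variables are separated, have the form $\sum_{m\le M}\sum_{n\le N}a'_ma_nc(mn)$, with coefficients $O(X^\eps)$, $MN\ll X$ and $M,N\ll X^{2/3}$. Extract the largest squares $u^2\mid m$ and $v^2\mid n$, and apply \eqref{eq:u}. The result is
\[
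\ll X^{O(\eps)}\sum_{u,v\le X}\frac{(MN)^{1/2}}{uv}(M+N)^{1/2}\ll X^{5/6+O(\eps)}.\qedhere
\]
\end{proof}

\section{Positivity and a reduction of Theorem \ref{thm:rec}}\label{sec:pos}

Regard $\Phi=(\Phi_{ij})_{0\le i,j\le3}$ as a power series whose coefficients are Hermitian matrices on $V^4$. We write $X^{(d)}$ for the coefficient of $t^d$ in $X$, and $X\le Y$ if all coefficients of $Y-X$ are positive semidefinite. The involution $\chi$ preserves this order. For $j\ge0$ and $l\ge1$ define vectors in $V^4$ by
\begin{equation}\label{eq:v}
\begin{aligned}
v_{j,0}&=\big(w_j,\ w_{j+1},\ b_j,\ 1_{j=0}\,e_3\big),\\
v_{j,l}&=\big(J^lw_j,\ 0,\ p^{1/2}\lambda J^lw_j,\ 1_{l=1}\,p^{1/2}\overline\psi Jw_{j+3}\big).
\end{aligned}
\end{equation}
Their four entries are numbered $0$ to $3$. Put $\ee_i=(e_{i\oplus j})_{0\le j\le3}$, so that $v_{0,0}=\ee_0$. Finally let
\[
\Theta=\sum_{j,l\ge0}v_{j,l}v_{j,l}^*t^{j+2l},\qquad\Phi^\square=\sum_{j,l\text{ even}}v_{j,l}v_{j,l}^*t^{j+2l},\qquad\Phi^\flat=\Phi-\Phi^\square.
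\]

\begin{lem}\label{lem:pos}
We have $\Theta_{i0}=\Phi_{i0}$ for all $i$, and $\Phi\ge\Theta$; in particular $\Phi^\flat\ge0$. There is an absolute constant $c_0>0$ such that
\[
\Phi^{\flat(i)}\ge c_0\,\ee_i\ee_i^*\quad(i=1,2,3),\qquad\Phi^{(2)}\ge c_0\lambda^2\,\ee_0\ee_0^*.
\]
\end{lem}

\begin{proof}
The first assertion is immediate from \eqref{eq:Phi} and \eqref{eq:v}. The identities $[b,b]=\chi e_0e_0^*+pt^2[w,w]$ and $[w,w]=e_0e_0^*+t[w^+,w^+]$ give
\begin{equation}\label{eq:Aprime}
A'=[w^+,w^+]+(\chi t+pt^3)A.
\end{equation}
We also have
\[
\Theta_{11}=[w^+,w^+],\quad\Theta_{22}=[b,b]+p\lambda^2\chi t^2A,\quad\Theta_{33}=\chi e_1e_1^*+p\chi t^2[w^{+++},w^{+++}].
\]
Since $w_{j+3}=\psi\lambda w_{j+1}-\psi^2w_{j-1}$, the last bracket is at most $8[w^+,w^+]+2t[w,w]$. Hence $\Theta_{jj}\le\frac8{25}\Phi_{jj}$ for $j=1,2,3$. A positive semidefinite $3\times3$ block matrix is at most three times its block diagonal. Therefore
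\begin{equation}\label{eq:gap}
\Phi-\Theta\ge\tfrac1{25}\diag(0,\Phi_{11},\Phi_{22},\Phi_{33}).
\end{equation}

Let $\zeta=(\zeta_0,\dots,\zeta_3)\in V^4$ and $1\le i\le3$, and put $\mathcal Q=\zeta^*\Phi^{\flat(i)}\zeta$. Let $v$ be $v_{1,0}$, $v_{0,1}$ or $v_{1,1}$ according as $i=1,2,3$, so that its entry $0$ is $e_i$. By \eqref{eq:gap}, the quantities $|v^*\zeta|^2$ and $\zeta_j^*\Phi_{jj}^{(i)}\zeta_j$ for $j\ge1$ are $O(\mathcal Q)$. As $\Theta_{jj}\le\Phi_{jj}$, the entries $j\ge1$ contribute $O(\mathcal Q^{1/2})$ to $v^*\zeta$. Hence $|e_i^*\zeta_0|^2\ll\mathcal Q$. Moreover
\[
A\ge(1+\chi t^2)(e_0e_0^*+te_1e_1^*),\qquad A'\ge(1+\chi t^2)(e_1e_1^*+te_2e_2^*).
\]
So for $j\ge1$ we have $\Phi_{jj}^{(i)}\ge e_he_h^*$ for both $h\equiv i+j\pmod2$. It follows that $|\ee_i^*\zeta|^2\ll\mathcal Q$.

For $\mathcal Q=\zeta^*\Phi^{(2)}\zeta$ the same argument applies to both $v_{2,0}$ and $v_{0,1}$. It bounds $w_2^*\zeta_0$, $e_2^*\zeta_0$ and $e_j^*\zeta_j$ ($j\ge1$) by $O(\mathcal Q^{1/2})$. Since $\lambda e_0=\overline\psi w_2+p^{-1/2}e_2$, we get $\lambda^2|\ee_0^*\zeta|^2\ll\mathcal Q$.
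\end{proof}

For the rest of the paper we assume $(E_\theta)$, fix $N\ge1$, and put
\[
K=N^{1-\theta}.
\]
For a sequence $a$ supported on $y\le N$ let $Z(s;a)=\sum_{y_1,y_2}a_{y_1}a_{y_2}Z(s;y_1,y_2)$. Note that there is no complex conjugation here.

Expand \eqref{eq:Z} by choosing at each prime one of $\Phi^\square$, $\Phi^\flat$ and a degree $d_p$. Such a choice contributes to the coefficient of $\nu^{-s}$ with $\nu=\eta\prod p^{d_p}$. Let $\nu^\flat$ be the product of $p^{d_p}$ over the primes where $\Phi^\flat$ was chosen. Write $Z=Z^\le+Z^>$ according as $\nu^\flat\le K$ or $\nu^\flat>K$, and let $Z_\nu^>$ denote the coefficients of $Z^>$. Tensor products of positive semidefinite matrices are positive semidefinite. So when $a$ is real, every choice makes a non-negative contribution.

The inverse Mellin transform of $L_0$ is
\[
W(\xi)=\sum_{l\mid Q^\infty}2(2\pi l\sqrt\xi)^{k-1}K_{k-1}(4\pi l\sqrt\xi),
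\]
where $K_{k-1}$ is the Bessel function. It is positive and decreasing, and decays rapidly at infinity. Put
\[
\Sigma(M;a)=\sum_\nu Z^>_\nu(a)W(\nu/M).
\]

\begin{prop}\label{prop:S}
Let $a$ be real with $\|a\|=1$, and supported on $y=n\ell^2\in(N/2,N]$ with $n$ in a single class modulo $Q$. If $0<\eps<1/2$ and $M^{1-\eps}\ge N^2/K$, then $\Sigma(M;a)\ll M^{1+O(\eps)}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:rec}]
At the cost of a logarithm, we may take $a$ as in Proposition \ref{prop:S}. Fix $\iota,\eta$, and put $\mathcal A(x)=\sum_ya_yC_{\iota,\eta}(x*y)$. By $(E_\theta)$, the $x\le K$ contribute $O_\eta(N^{1+\eps})$ to $\sum|\mathcal A(x)|^2$.

Define $M$ by $M^{1-\eps}=\max(H,N^2/K)$, and put $P=(M/H)^{1/2}\ge M^{\eps/2}$. We may suppose that $M$ is large. Let $K<x\le H$, and let $p\le P$ be a prime not dividing $Qx$. Choose $\Phi^\flat$ with degree $v_{p'}(x)$ at each $p'\mid x$, either part with degree $2$ at $p$, and $\Phi^{\square(0)}=\ee_0\ee_0^*$ elsewhere. These two choices have $\nu^\flat\ge x>K$, so Lemma \ref{lem:pos} gives
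\[
Z^>_{\eta xp^2}(a)\gg x^{-\eps}\lambda(p)^2|\mathcal A(x)|^2.
\]
Here $W(\eta xp^2/M)\ge W(\eta)$, and each $\nu$ arises from $O(\log M)$ pairs $(x,p)$. Summing over these pairs with \eqref{eq:PNT}, we obtain
\[
\sum_{K<x\le H}|\mathcal A(x)|^2\ll_\eta M^{2\eps}P^{-1}\Sigma(M;a)\ll M^{O(\eps)}(HM)^{1/2}.
\]
As $N^2/K=N^{1+\theta}$, this is the required bound.
\end{proof}

\section{An explicit formula for $\Sigma(M;a)$}\label{sec:explicit}

Define a Dirichlet series $\Psi(s;a)=\sum_\nu\Psi_\nu(a)\nu^{-s}$ by
\[
Z^\le(s;a)=R(s)\Psi(s;a).
\]
The following bound for its coefficients is proved in Section \ref{sec:Psi}.

\begin{prop}\label{prop:Psi}
For every complex sequence $a$ supported on $y\le N$,
\[
\sum_\nu|\Psi_\nu(a)|\,\nu^{-\eps}(1+\nu/K)^{-1/2}\ll N^{1+\eps}\|a\|^2.
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:S}]
Note that $M\ge N$. Put $a^{(s)}_y=a_yy^{s-1/2}$, so that $\|a^{(s)}\|^2\asymp N^{2\Re s-1}$ in vertical strips. For large $\sigma$, a contour shift and Proposition \ref{prop:FE} give
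\[
\frac1{2\pi i}\int_{(\sigma)}L_0(s)Z(s;a)M^s\,ds=\mathcal R+\frac1{2\pi i}\int_{(\sigma)}L_0(s)Z(s;a^{(s)})M^{1-s}\,ds.
\]
The sum $\mathcal R$ of the residues at $1$ and $0$ satisfies
\[
\mathcal R\ll(M+N)N^\eps\sum_{n,d}\Big(\sum_\ell\frac{|a_{nd^2\ell^2}|}{\sqrt\ell}\Big)^2\ll M^{1+2\eps},
\]
where $d$ stands for $(\ell_1,\ell_2)$, and the last step is Cauchy's inequality.

On the left, $Z^>$ contributes $\Sigma(M;a)$. On the right it contributes
\[
\sum_{y_1,y_2}\frac{Ma_{y_1}a_{y_2}}{\sqrt{y_1y_2}}\sum_\nu Z^>_\nu(y_1,y_2)W\Big(\frac{\nu M}{y_1y_2}\Big).
\]
This is $O(1)$, because $\nu>K/Q$, the argument of $W$ is at least $M^\eps\nu/K$, and the coefficients grow polynomially. We arrive at
\begin{equation}\label{eq:explicit}
\Sigma(M;a)=\frac1{2\pi i}\int_{(\sigma)}L_0(s)R(s)\Big\{\Psi(s;a^{(s)})M^{1-s}-\Psi(s;a)M^s\Big\}\,ds+O(M^{1+2\eps}).
\end{equation}

Split both series $\Psi$ at $\nu=K$. For the terms $\nu>K$, move the contour to $\Re s=\frac12+\eps$. By Proposition \ref{prop:Psi} they contribute
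\[
\ll M^{1/2+O(\eps)}NK^{-1/2}\ll M^{1+O(\eps)}.
\]
For the terms $\nu\le K$, the expression in braces is entire. It vanishes at $s=\frac12$, since $a^{(1/2)}=a$, and so it cancels the pole of $R$. We may therefore move the contour to $\Re s=\eps$. There Proposition \ref{prop:Psi} bounds the expression in braces by $M^{O(\eps)}(M+N)$. This completes the proof.
\end{proof}

\section{Proof of Proposition \ref{prop:Psi}}\label{sec:Psi}

\subsection{The local terms}
A \emph{monomial} at $p$ is a term $\beta t^de_{x_1}e_{x_2}^*$ placed in the block $(i_1,i_2)$, together with a label $d^\flat$ satisfying $0\le d^\flat\le d$. Its \emph{sides} are the pairs $(i_1,x_1)$ and $(i_2,x_2)$. The side $(0,0)$ is called \emph{blank}. A \emph{mode} of the side $(i,x)$ is a pair $(g,h)$ as follows:
\[
(g,h)=\begin{cases}(0,x)&\text{if }i=0,\\(i,0)&\text{if }i\ne0\text{ and }x\text{ is even},\\(i,1)\text{ or }(i-1,0)&\text{if }i\ne0\text{ and }x\text{ is odd}.\end{cases}
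\]
When we apply $(E_\theta)$, the range of the columns will shrink by $p^g$ and that of the rows will grow by $p^h$.

\begin{lem}\label{lem:local}
The series $R_p^{-1}\Phi^\square-\ee_0\ee_0^*$ is a sum of monomials with label $0$. For each $n\ge0$, the series $R_p^{-1}\Phi^{\flat(n)}t^n$ is a sum of monomials with label $n$. These decompositions can be chosen so that there are $(d+2)^{O(1)}$ monomials of degree $d$ in all, those of degree $0$ have $i_1,i_2\ne0$, and each monomial has modes $(g_1,h_1)$, $(g_2,h_2)$ with
\begin{equation}\label{eq:local}
|\beta|^2p^{z}\le(d+2)^{O(1)}\min\big(p^{g_1+g_2},\ p^{d+g_1-h_2},\ p^{d+g_2-h_1},\ p^{d+d^\flat-h_1-h_2}\big).
\end{equation}
Here $z$ is the number of blank sides, and the constants are absolute.
\end{lem}

\begin{proof}
We expand $\Phi^\square$ and $\Phi^\flat$ using \eqref{eq:v} and the blocks $\Phi_{ii}$, $i\ge1$. The count of monomials and the assertion about degree $0$ are then clear. In this proof $\ll$ hides powers of $d+2$. The polynomial $R_p^{-1}=1+O(t^2)$ has bounded degree and coefficients, so multiplication by it preserves \eqref{eq:local}.

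Let $\beta e_x$ be a component of entry $i$ of a vector. Put $\mathcal B=p|\beta|^2$ if $(i,x)$ is blank, and $\mathcal B=|\beta|^2$ otherwise. Call the component \emph{small} if, for some mode,
\[
\mathcal B\ll p^g\qquad\text{and}\qquad\mathcal B\ll p^{(d+d^\flat)/2-h}.
\]
A product of two small components satisfies \eqref{eq:local}.

Consider $v_{j,l}$, with $d=j+2l$. Take $d^\flat=0$ if $j$ and $l$ are even, and $d^\flat=d$ otherwise. In entry $1$ we have $\mathcal B\ll1$. In entries $2$ and $3$, either $\mathcal B\ll1$, or $\mathcal B\ll p$ and $d\ge2$. All these components are small in the mode with $h=0$. For entry $0$ there are three cases.
\begin{itemize}
\item If $j$ is odd, it is a multiple of $e_1$ or $e_3$ with $\mathcal B\ll1$ and $h\le d$. This is small.
\item If $j$ is even and $l$ is odd, its component along $e_2$ has $\mathcal B\ll1$ and $h=2\le d$. Its component along $e_0$ has $|\beta|^2\ll1/p$. Both are small.
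\item If $j$ and $l$ are even, its component along $e_2$ has $\mathcal B\ll1/p$ and occurs only for $d\ge2$, so it is small. Its component along $e_0$ has modulus $|\lambda(p^{j/2})|$; we call it \emph{exceptional}.
\end{itemize}

By Lemma \ref{lem:pos}, the blocks $(i,0)$ and $(0,i)$ of $\Phi^\flat$ come from the $v_{j,l}$ with $j,l$ not both even. They satisfy \eqref{eq:local} by the above. The remaining blocks consist of the corresponding blocks of $-\Phi^\square$, which involve only small components, and of the $\Phi_{ii}$. By \eqref{eq:Phi} and \eqref{eq:Aprime}, a monomial of $\Phi_{ii}$ has $|\beta|\ll p^m$ for some integer $m$ with $0\le m\le i$ and $2m\le d=d^\flat$. If $m=0$, use the modes with $h=0$. Otherwise use those with $g=i$, and note that $m+1\le d$. In both cases \eqref{eq:local} holds.

It remains to treat the products in $\Phi^\square$ that involve an exceptional component. The products of two of them add up to
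\[
(1-t^4)^{-1}\sum_{j\ge0}\lambda(p^j)^2t^{2j}=R_p(t).
\]
After division by $R_p$ they cancel exactly against the block $(0,0)$ of $\ee_0\ee_0^*$. The product of an exceptional component and another component $\beta e_x$ satisfies \eqref{eq:local} provided that
\[
p|\beta|^2\ll\min(p^g,p^{d-h}).
\]
Having multiplied by $R_p^{-1}$ and subtracted $\ee_0\ee_0^*$, we are left only with degrees $d\ge2$. For $j,l$ even, the components in question in entries $0,1,2,3$ have $|\beta|^2\ll p^{-1},1,p,1$ respectively. They admit the modes $(0,2)$, $(1,1)$, $(2,0)$, $(2,0)$. The inequality holds in each case.
\end{proof}

\subsection{Summing the terms}
Let $\tau$ denote a finite set of primes not dividing $Q$, together with one monomial from Lemma \ref{lem:local} at each. Taking products over these primes, put
\[
q=\prod p,\quad\beta_\tau=\prod\beta,\quad\nu_\tau=\prod p^d,\quad\nu^\flat_\tau=\prod p^{d^\flat},\quad G_j=\prod p^{g_j},\quad H_j=\prod p^{h_j}.
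\]
Let $U_j$ be the product of the primes at which side $j$ is blank. Define
\[
\mathcal A_1(\tau)=\sum_ya_yC(\tilde y).
\]
Here $y$ runs over the elements with $v_p(y)=i_1$ at every prime of $\tau$, and $\tilde y$ is obtained from $y$ by changing each such exponent to $x_1$. Define $\mathcal A_2(\tau)$ in the same way from the second sides and the sequence $\overline a$. Expanding the Euler product, with the term $\ee_0\ee_0^*$ at all primes outside $\tau$, gives
\[
\Psi(s;a)=\sum_{\iota,\eta}\ \sum_{\nu_\tau^\flat\le K}\beta_\tau\,\mathcal A_1(\tau)\overline{\mathcal A_2(\tau)}\,(\eta\nu_\tau)^{-s}.
\]
A prime carrying a monomial of degree $0$ must divide $y$, so we may assume that $q\le N\nu_\tau$.

Multiply each of the four inequalities \eqref{eq:local} over the primes of $\tau$, and use $\nu^\flat_\tau\le K$. This gives
\[
|\beta_\tau|^2\prod_{j=1,2}U_j\Big(\frac1{G_j}+\frac{H_j}K\Big)\ll(q\nu_\tau)^{\eps/8}\Big(1+\frac{\nu_\tau}K\Big).
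\]
The sum of $\eta^{-\eps/2}$ over all $\eta$ converges. By the inequality of arithmetic and geometric means, it therefore suffices to prove, for each $\iota,\eta$ and each side $j$, that
\begin{equation}\label{eq:side}
\sum_\tau\frac{(q\nu_\tau)^{\eps/16}}{\nu_\tau^\eps}\,\frac{|\mathcal A_j(\tau)|^2}{U_j(1/G_j+H_j/K)}\ll\eta^{\eps/2}N^{1+\eps}\|a\|^2.
\end{equation}

We take $j=1$ and drop the index. Let $y_0=\prod p^i$. Let $x'$ and $x''$ be the products of $p^x$ over the primes of $\tau$ with $i=0$ and with $i\ne0$, respectively. Denote by $\mathcal D$ the data consisting of $y_0$, $x''$ and the modes at the primes dividing $y_0$. Then $G$ depends only on $\mathcal D$, and $H$ only on $\mathcal D$ and $x'$. We have
\[
\mathcal A(\tau)=\sum_{(y,\,y_0x'U)=1}a_{y_0y}\,C(x'*x''*y)=\sum_{n\mid x'U}\mu(n)\mathcal A(\mathcal D,n,x'),
\]
where $\mathcal A(\mathcal D,n,x')$ is the same sum taken over $y$ with $(y,y_0)=1$ and $n\mid y$. Hence
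\[
|\mathcal A(\tau)|^2\ll q^{\eps/16}\sum_{n\ge1}|\mathcal A(\mathcal D,n,x')|^2.
\]
Since $q\le N\nu_\tau$ and $H\le q^3$, we have $(q\nu_\tau)^{\eps/8}\nu_\tau^{-\eps}\le N^{\eps/2}H^{-\eps/12}(q\nu_\tau)^{-\eps/8}$. For given $\mathcal D$ and $x'$, the count of monomials in Lemma \ref{lem:local} yields
\[
\sum_\tau\frac{(q\nu_\tau)^{-\eps/8}}U\le\prod_{p\mid y_0x'}O(p^{-\eps/8})\prod_p\big(1+O(p^{-1-\eps/8})\big)\ll1.
\]
So the left side of \eqref{eq:side} is
\begin{equation}\label{eq:last}
\ll N^{\eps/2}\sum_{\mathcal D,n}\ \sum_{x'}\frac{H^{-\eps/12}\,|\mathcal A(\mathcal D,n,x')|^2}{1/G+H/K}.
\end{equation}

Fix $\mathcal D$ and $n$. Write $x''=m_0m_1\ell^2$, where $m_h$ is the product of the primes with odd exponent in $x''$ whose mode has second coordinate $h$. Then $H=x'm_1$ and $G=y_0/m_0$. By \eqref{eq:twist}, $C(x'*x''*y)$ equals $C(x'm_1*ym_0)$ times a sign depending only on $x'$ and a sign depending only on $y$. The row index $x'm_1$ is $H$, and the column index $ym_0$ is at most $N/G$. As $N^\theta=N/K$, the hypothesis $(E_\theta)$ gives, for every $H_0\ge1$,
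\[
\sum_{x':\ H\le H_0}|\mathcal A(\mathcal D,n,x')|^2\ll(\eta H_0N)^{\eps/24}N\Big(\frac1G+\frac{H_0}K\Big)\sum_{y_0n\mid y}|a_y|^2.
\]
Insert this in \eqref{eq:last} and sum over dyadic ranges of $H$. A given $y\le N$ is counted for $O(N^{\eps/4})$ pairs $(\mathcal D,n)$. This proves \eqref{eq:side}, and with it Proposition \ref{prop:Psi}. \qed

\end{document}
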